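\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\H{{\mathcal H}}
\def\A{{\mathcal A}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cZ{{\mathcal Z}}
\def\e{\mathbf{e}}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rk}}
\def\Th{\operatorname{Th}}
\def\IM{\operatorname{Im}}
\def\RE{\operatorname{Re}}
\def\Sym{\operatorname{Sym}}
\def\Proj{\operatorname{Proj}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title[Siegel modular forms from code polynomials]{Siegel modular forms from code polynomials in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For binary codes the theta map misses Siegel modular forms of arbitrarily large weight as soon as the genus $g$ is at least $4$. We prove that an alphabet of almost linear size repairs this in every genus. If $4$ divides $r$ and $r\geq Cg\log^3(2g)$, every Siegel modular form of large weight divisible by $4$ comes from a code polynomial over $\Z/r\Z$, and the Satake compactification is embedded in the associated projective variety. The bound is optimal up to the logarithmic factor.
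\end{abstract}
\maketitle

\section{Introduction}

The graded ring $M(\Gamma_g)$ of Siegel modular forms is known explicitly only in very small genus. One of Igusa's ways of approaching it was to start from the theta-constants, which give the modular forms of a certain level after normalization, and then to take invariants of a finite group, cf.\ \cite{Ig1}.\smallskip

Duke \cite{Du} and Runge \cite{Ru} connected this method with coding theory. The relevant invariants are the weight enumerators of self-dual codes, and the theta map turns them into modular forms. For $g\leq 3$ Runge found that no normalization is needed, so that the ring of modular forms of even weight is a quotient of the ring of invariants of a finite linear group.\smallskip

The hope of continuing in this way with binary codes was ended by Oura and Salvati Manni \cite{OS}. They proved that for every $g\geq4$ the projective map attached to the theta map is not an embedding. Hence surjectivity fails in infinitely many weights.\smallskip

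The same construction is available for codes over $\Z/r\Z$ and theta-constants of any even order $r$, cf.\ \cite{BDHO}, and the code polynomials are again the invariants of a finite group, cf.\ \cite{NRS}. One may therefore ask how large the alphabet must be for Runge's method to work in genus $g$. For $r$ divisible by $4$ the difficulty lies at the boundary. There the variety of theta-constants need not be normal, as Igusa showed for $r=4$ and $g\geq 6$, cf.\ \cite{Ig2}.\smallskip

We answer this question up to a logarithmic factor. We show that the map
$$\Th_r:R_{g,r}\to M(\Gamma_g)^{(4)}$$
is surjective in all large weights when $4\mid r$ and $r\geq Cg\log^3(2g)$, while for large $g$ and $r\leq g/18$ it is surjective in no large weight. Here $R_{g,r}$ is the ring of code polynomials over $\Z/r\Z$, the exponent $(4)$ selects the weights divisible by $4$, and $C$ is an absolute constant.\smallskip

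The proof has three steps. In Section 3 we show that the cusp forms are generated, over the second order theta-constants, by theta series of lattices of rank $O(g)$. In Section 4 we show that a unimodular quadratic form in $n$ variables becomes a sum of squares of integral linear forms after multiplication by any integer $q\geq Cn\log^3n$. This is the integrability problem of Conway and Sloane \cite{CS}, for which the best earlier bound we know of is $\exp O(\sqrt n)$, cf.\ \cite{BCIL}. In Section 5 we combine the two results by walking along Kneser's graph of neighbours.

\section{Notation and Context}

The letter $C$ denotes a positive absolute constant, not always the same. We write $X'$ for the transpose, $X[x]=x'Xx$ and $\e(w)=e^{2\pi iw}$. Lattices are positive definite, $L^*$ is the dual of $L$, and $|L|$ is the covolume of $L$ in its real span. The product of two spaces of functions is the span of the products of their elements.

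Let $\H_g$ be the Siegel upper half space and $\Gamma_g=Sp(g,\Z)$. We denote by $\Gamma_g(m)$ the principal congruence subgroup, by $\Gamma_g(r,2r)$ Igusa's subgroup, and by $[\Gamma_g,k]$ the space of modular forms of weight $k$. A bar indicates the Satake compactification, and $\Phi$ is Siegel's operator.\smallskip

For an integral lattice $L$ of rank $n$, let $W(L)$ be the span of the functions
$$\sum_{x\in a+L^g}\e\Big(\sum_{i,j}(x_i,x_j)\tau_{ij}\Big),\qquad a\in(\tfrac12L^*)^g.$$
These are the theta series with characteristics of the even lattice $\sqrt2L$. They have weight $n/2$, and $W(L)$ is stable under $\Gamma_g$. We have
\begin{equation}\label{W}
W(L\oplus L')=W(L)W(L'),\qquad W(L_1)\subset W(L),
\end{equation}
the inclusion holding when $L$ has finite index in an integral lattice $L_1$.

The space $W(L)$ has no base point in $\H_g$. Indeed it contains all second order theta-constants of the period matrix $G\otimes\tau$, where $G$ is a Gram matrix of $L$. Since it is stable under $\Gamma_g$ and $\Phi$ maps it onto the corresponding space in genus $g-1$, it has no base point on the Satake boundary either.\smallskip

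Let $r$ be even. The theta-constants of order $r$ are
$$\theta_r[a](\tau)=\sum_{x\in a/r+\Z^g}\e\big(\tfrac r2\tau[x]\big),\qquad a\in(\Z/r\Z)^g.$$
They generate a graded ring $\A_r$ whose part of degree $n$ is $\A_r^n=W(\sqrt{r/2}\,\Z^n)$, and they define a surjective morphism
$$th_r:\overline{\H_g/\Gamma_g(r,2r)}\to\Proj\A_r.$$
Multiplication by an integral quaternion of norm $j$ embeds $\sqrt j\,\Z^4$ in $\Z^4$. Hence
\begin{equation}\label{four}
\A_2^n\subset\A_r^n\qquad\text{if }4\mid n.
\end{equation}

A Type II code is a self-dual submodule $\mathcal C\subset(\Z/r\Z)^n$ whose words satisfy $\sum c_i^2\equiv0\bmod 2r$. Such codes exist exactly when $8\mid n$. The complete weight enumerator of genus $g$ is $\sum_c\prod_{i=1}^nF_{c_i}$, where $c$ runs over the $g\times n$ matrices with rows in $\mathcal C$ and $c_i$ is the $i$-th column. These enumerators span the ring $R_{g,r}=\bigoplus R_{g,r}^n$ of code polynomials.

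The theta map $\Th_r$ substitutes $\theta_r[a]$ for $F_a$. It sends the enumerator of $\mathcal C$ to the theta series $\vartheta_{\Lambda(\mathcal C)}$ of the even unimodular lattice
$$\Lambda(\mathcal C)=r^{-1/2}\{x\in\Z^n:\ x\bmod r\in\mathcal C\},$$
cf.\ \cite{BDHO}. In particular
\begin{equation}\label{Phi}
\Phi\big(\Th_r(R_{g,r}^n)\big)=\Th_r(R_{g-1,r}^n).
\end{equation}

By the theorem of Nebe, Rains and Sloane (\cite{NRS}, Chapter 5), $R_{g,r}$ is the full ring of invariants of the Clifford--Weil group. Up to eighth roots of unity this is the finite group of matrices by which $\Gamma_g$ acts on the $F_a$ in the theta transformation formula. Averaging over it we obtain
\begin{equation}\label{inv}
\Th_r(R_{g,r}^n)=\A_r^n\cap[\Gamma_g,n/2]\qquad\text{if }8\mid n.
\end{equation}
Moreover $th_r$ descends to a morphism
$$\Theta_r:\overline{\H_g/\Gamma_g}\to\Proj R_{g,r}.$$

\section{The multiplication map}

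In this section $m$ is a multiple of $4$ and $\Gamma=\Gamma_g(m)$. Let $v_2$ be the multiplier of the second order theta-constants. For $k\in\frac12\Z$ we denote by $S_k$ the space of cusp forms of weight $k$ and multiplier $v_2^{2k}$ for $\Gamma$. The multiplier is trivial when $k$ is even.

Our first result amounts to the surjectivity of the restriction of Jacobi cusp forms of index one to $z=0$, a map studied in genus one in \cite{AB}. The unfolding in the proof is that of the Rankin convolution of \cite{KS} and \cite{Ya}.

\begin{prop}\label{mult}
If $k\geq Cg$, then $S_k=\A_2^1\,S_{k-1/2}$.
\end{prop}

{\it Proof}. Suppose that $F\in S_k$ is nonzero and orthogonal to the right hand side. We shall derive a contradiction.

For $\tau,\sigma\in\H_g$ put $Y=\IM\tau$ and
$$b=\det\Big(\frac{\tau-\bar\sigma}{2i}\Big)^{-1},\qquad\kappa=|b|\det(Y\IM\sigma)^{1/2}.$$
For a row vector $v=(\lambda',\mu')\in\R^{2g}$ put
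$$E_v(\tau,\sigma)=\e\big(-(\tau\lambda+\mu)'(\tau-\bar\sigma)^{-1}(\bar\sigma\lambda+\mu)\big),$$
$$|v|_\tau^2=(\tau\lambda+\mu)'Y^{-1}(\bar\tau\lambda+\mu).$$
For $\gamma\in Sp(g,\R)$ we have $E_v(\gamma\tau,\gamma\sigma)=E_{v\gamma}(\tau,\sigma)$ and $|v|_{\gamma\tau}=|v\gamma|_\tau$, and $\kappa$ is invariant. Poisson summation in $x$ gives
\begin{equation}\label{kernel}
\sum_a\theta_2[a](\tau)\overline{\theta_2[a](\sigma)}
=\sum_{\lambda\in\Z^g}\sum_{x\in\frac12\Z^g}\e(\tau[x+\lambda]-\bar\sigma[x])
=b^{1/2}\sum_{v\in\Z^{2g}}E_v.
\end{equation}

Let $d\sigma$ be the invariant measure. We recall that for $l>2g$ the integral $\int\kappa^l d\sigma$ is finite, a multiple of $b^l$ reproduces the cusp forms of weight $l$, and the Poincar\'e series of $\bar b^{\,l}$ is a cusp form in $\sigma$; cf.\ \cite{Kl}, \S6, where the proofs also apply with a unitary multiplier. Define
$$K_vF(\tau)=c_k\int_{\H_g}F(\sigma)\,b^kE_v\,\det(\IM\sigma)^k\,d\sigma,$$
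with $c_k$ such that $K_0F=F$.

Any pair $(\tau,\sigma)$ can be moved to $(i1_g,\,i\operatorname{diag}(y_j))$, and there
$$|E_v|=\exp\Big(-2\pi\sum_j\frac{y_j\lambda_j^2+\mu_j^2}{1+y_j}\Big)\leq\exp\Big(-\frac\pi2\kappa^2|v|_\tau^2\Big).$$
Thus $E_v=O\big((\kappa|v|_\tau)^{-2g-1}\big)$ for $v\neq0$. On Siegel sets $\sum_{v\ne0}|v|_\tau^{-2g-1}$ grows polynomially and cusp forms decay exponentially. Hence, for $k>4g+1$, all the sums and integrals below converge absolutely.

The form $F$ is orthogonal to the product of $\theta_2[a]$ and the Poincar\'e series of $\bar b^{\,k-1/2}$. We unfold this relation, multiply it by $\theta_2[a](\tau)$ and sum over $a$. By \eqref{kernel} we get $\sum_vK_vF=0$, and so
\begin{equation}\label{zero}
\int_{\Gamma\backslash\H_g}\sum_{v\in\Z^{2g}}K_vF\cdot\bar F\,\det Y^k\,d\tau=0.
\end{equation}

We compute $K_v$ for $v=(0,\mu')$. Up to a constant independent of $\mu$, the kernel $b^kE_v$ equals
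$$\int_{\R^{2k\times g}}\e\big(\tr(X'X(\tau-\bar\sigma))+2(X\mu)_1\big)\,dX.$$
When $X'X=T$ is fixed, $X\mu$ is uniformly distributed on a sphere of radius $\sqrt{T[\mu]}$. Hence, as a function of $\RE(\tau-\sigma)$, this kernel has the Fourier transform of $b^k$ multiplied by $\Psi(16\pi^2T[\mu])$, where
$$\Psi(y)=\int_{S^{2k-1}}e^{i\sqrt y\,u_1}du=\Gamma(k)\Big(\frac2{\sqrt y}\Big)^{\nu}J_\nu(\sqrt y),\qquad\nu=k-1.$$
So $K_v$ multiplies the Fourier coefficient of index $T$ by $\Psi(16\pi^2T[\mu])$.

Now split \eqref{zero} into $\Gamma$-orbits and unfold. To treat a nonzero orbit we may replace $F$ by a translate under $\Gamma_g$ and assume $v=(0,\dots,0,\ell)$. Write
$$\tau=\begin{pmatrix}\tau_1&z\\z'&w\end{pmatrix},\qquad F=\sum_{t>0}\phi_t(\tau_1,z)\e(tw),\qquad\eta=\frac{\det Y}{\det\IM\tau_1}.$$
Then $|v|_\tau^2=\ell^2/\eta$. The stabilizer of $v$ has a fundamental domain on which $(\tau_1,z)$, $\RE w\bmod m$ and $\eta>0$ vary independently. After integration over $\RE w$, the orbit therefore contributes
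$$\sum_t\Psi(16\pi^2\ell^2t)\,N_t\int_0^\infty e^{-4\pi t\eta}\eta^{k-g-1}d\eta$$
with numbers $N_t\geq0$. If we unfold instead $|F|^2\det Y^k\sum_v h(|v|^2_\tau)$ with $h\geq0$, we obtain the same expression, without $\Psi$ and with $h(\ell^2/\eta)$ inside the integral.

Collecting all orbits, we find a positive measure $\mathfrak m$ on $[0,\infty)$, with an atom $\|F\|^2$ at $0$, having two properties. First,
\begin{equation}\label{psi}
\int\Psi\,d\mathfrak m=0.
\end{equation}
Secondly, if $\cN(R)=\mathfrak m([0,R])$ and $U$ is a Gamma variable of shape $k-g$, then
$$M(\rho):=\int_{\Gamma\backslash\H_g}|F|^2\det Y^k\,\#\{v:4\pi k|v|_\tau^2\leq\rho\}\,d\tau=\E\,\cN(\rho U/k).$$

The usual packing argument in dimension $2g$ gives $M(c\rho)\leq(9c)^gM(\rho)<\infty$ for $c\geq1$. Since $U\geq k/2$ with probability at least $1/2$, we have $\cN(\rho/2)\leq2M(\rho)$. Consequently
$$M(\rho)\leq\cN(2\rho)+2M(\rho)\,\E\big[(18U/k)^g\,1_{U>2k}\big].$$
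The last expectation is at most
$$18^g\,\E\,e^{gU/k+(U-2k)/3}\leq18^ge^{-2k/3}(2/3-g/k)^{-k},$$
which is less than $1/4$ for $k\geq Cg$. Thus $M(\rho)\leq2\cN(2\rho)$, and
\begin{equation}\label{doubling}
\cN(cR)\leq2M(2cR)\leq2(36c)^gM(R/2)\leq4(36c)^g\cN(R).
\end{equation}

The positive zeros $j_i$ of $J_\nu$ exceed $\nu$ and satisfy $\sum j_i^{-2}=1/(4k)$, and $\Psi(y)=\prod(1-y/j_i^2)$. Hence $\Psi\geq0$ on $[0,\nu^2]$ and $\Psi\geq e^{-\nu/8}$ on $[0,\nu^2/4]$. For $y\geq\nu^2$ and large $\nu$, the bound $|J_\nu|\leq1$ and Stirling's formula give $|\Psi(y)|\leq(3/4)^\nu(\nu^2/y)^{\nu/2}$. Applying \eqref{doubling} to the intervals $[2^i\nu^2,2^{i+1}\nu^2]$ we get
$$\int\Psi\,d\mathfrak m\geq\cN(\nu^2/4)\Big(e^{-\nu/8}-4\,(3/4)^\nu\sum_{i\geq0}2^{-i\nu/2}(288\cdot2^i)^g\Big).$$
As $e^{-1/8}>3/4$, this is positive for $k\geq Cg$, against \eqref{psi}.\qed\medskip

We also need a version with level of B\"ocherer's solution of the basis problem \cite{Bo}. It is a standard consequence of the doubling method in the stable range, cf.\ \cite{Li}. We give the argument because the exact level matters.

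\begin{prop}\label{basis}
If $4\mid k$ and $k>2g+1$, then $S_k\subset\sum_\Lambda W(\sqrt{m/2}\,\Lambda)$, where $\Lambda$ runs over the even unimodular lattices of rank $2k$.
\end{prop}

{\it Proof}. Let $K=\sqrt m\,E_8^{k/4}$, $V=K\otimes\Q$ and $G=Sp(g)$. Let $\omega$ be the Weil representation of $G(\mathbb A)\times O(V)(\mathbb A)$ and $\theta_\varphi$ the theta kernel of a Schwartz function $\varphi$. We write $[G]=G(\Q)\backslash G(\mathbb A)$. Since $2k>4g+2$, the Siegel--Weil formula \cite{We} and the unfolding of \cite{GPR}, Part A, give for every cusp form $f$
\begin{equation}\label{doub}
\int_{[O(V)]}\!\theta_\varphi(x,u)\int_{[G]}\!f(y)\overline{\theta_\varphi(y,u)}\,dy\,du
=c\int_{G(\mathbb A)}\!\langle\varphi,\omega(h)\varphi\rangle f(xh)\,dh
\end{equation}
with $c>0$. We take $\varphi=\otimes\varphi_p$, where $\varphi_\infty$ is the Gaussian and $\varphi_p$ is the characteristic function of $K_p^g$ for $p\nmid m$.

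For $p\mid m$ the lattice $K_p$ is a sum of $k$ hyperbolic planes scaled by $m$. So $\omega_p$ has a model on the functions on $M_{k\times2g}(\Q_p)$, in which $G(\Q_p)$ acts by right multiplication. The functions on $(K_p^*/K_p)^g$ are the vectors fixed by the subgroup $K_p\otimes\Z_p^{2g}$ of the Heisenberg group. In the new model they become the functions on $m^{-1}M_{k\times2g}(\Z_p)/M_{k\times2g}(\Z_p)$. Among these let $\varphi_p$ be the characteristic function of the class of $m^{-1}\binom{1_{2g}}{0}$. Looking at the upper block, we see that $\langle\varphi_p,\omega_p(h)\varphi_p\rangle$ is a positive constant if $h\equiv1\bmod m$, and zero otherwise.

The space $S_k$ is spanned by eigenforms $f$ of the Hecke operators prime to $m$. For such an $f$ the right hand side of \eqref{doub} is a multiple of $f$. The primes dividing $m$ contribute positive factors, and so does the real place, by the reproducing formula. By \cite{GPR} the other primes contribute
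$$L^{(m)}(k-g,f,\mathrm{St})\Big/\Big(\zeta^{(m)}(k)\prod_{i=1}^g\zeta^{(m)}(2k-2i)\Big).$$
This is not zero, because the Euler products converge absolutely for $k-g>g+1$. The left hand side of \eqref{doub} is a finite combination of theta series with characteristics of lattices in the genus of $K$, and these lattices have the form $\sqrt m\,\Lambda$.\qed

\section{The Gram map}

Let $L$ be a unimodular lattice of large even rank $n$, and let $\Sym$ be the space of symmetric endomorphisms of $L\otimes\R$, with scalar product $\tr(AB)$. In this section we study the map
$$(x_1,\dots,x_N)\mapsto\sum x_i\otimes x_i\in\Sym,\qquad x_i\in L,$$
where $x\otimes x$ sends $y$ to $(x,y)x$. We call its image $\cS$. We first show that $\cS$ contains almost all integral points with respect to a Wishart distribution. Then we write a scalar $q$ as a sum of four elements of $\cS$.

We choose large absolute constants $C_0,C_1,C_2$, in this order, and an integer $q$ with $C_2n\log^3n\leq q\leq3C_2n\log^3n$. We set
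$$t=C_0\log n,\quad N=\lceil C_1n\log n\rceil,\quad\nu=2N-n-1,\quad s=\pi q/\nu,\quad\delta=n^{-10}.$$
Thus $s$ has order $\log^2n$, and $s/t^2$ is as large as we please. The symbol $o(1)$ refers to $n\to\infty$ and is uniform in $L$ and $q$.

The $x\otimes x$ span the integral lattice $\cZ=\{T\in\Sym:TL\subset L\}$. Its dual for the pairing $\e(\tr(AT)/2)$ is the sublattice $\cZ_0$, of index $2^n$, formed by the $B$ for which $B[x]$ is even on $L$. We normalize $dT$ and $dA$ so that $\cZ$ and $\cZ_0$, respectively, have covolume one. Put
$$\theta(A)=s^{-n/2}\sum_{x\in L}e^{-\pi|x|^2/s+\pi iA[x]},\qquad\varphi(A)=\det(1-isA)^{-1/2},$$
$$D(A)=\det(1+s^2A^2)^{1/2}=|\varphi(A)|^{-2},\qquad I=\int_{\Sym}D(A)^{-N}dA.$$
The Fourier coefficients of $\theta^N$ are supported on $\cS$.\smallskip

We recall the reverse Minkowski theorem of Regev and Stephens-Davidowitz (\cite{RS}, Theorems 1.2 and 1.3) in the following form.

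\begin{thm}\label{RM}
Let $P$ be a lattice of rank $d$ all of whose nonzero sublattices have covolume at least $1$, and let $u\geq10(\log d+2)$. Then
$$\sum_{w\in P}e^{-\pi u^2|w|^2}\leq\frac32,\qquad\sum_{w\in P}e^{-\pi|w|^2/a^2}\leq(Cau)^{d/2}\quad(1/u\leq a\leq u).$$
\end{thm}

If $\rk P\leq n^2$ and all nonzero sublattices $J\subset P$ satisfy $|J|\geq t^{\rk J}$, it follows that
\begin{equation}\label{smooth}
\sum_{0\neq w\in P}e^{-|w|^2/2}\leq e^{-t^2/4}\sum_{w\in P}e^{-|w|^2/4}\leq\delta.
\end{equation}

We also need an elementary count. If $P$ is integral of rank $d$, then
\begin{equation}\label{count}
\sum_J|J|^{-2d}\leq(Cd)^{jd},
\end{equation}
where $J$ runs over the primitive sublattices of rank $j$. Indeed, by Minkowski's second theorem, $J$ is determined by $j$ independent vectors whose lengths have product at most $j^{j/2}|J|$. Moreover $\sum_{v\neq0}|v|^{-2d}\leq C^d$, since at most $(3R)^d$ vectors have length at most $R$ when $R\geq 1$.

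\begin{prop}\label{L2}
We have $\int_{\Sym/\cZ_0}|\theta|^{2N}dA\leq(1+o(1))I$.
\end{prop}

{\it Proof}. Let $\cL$ be $L\oplus L$ with the metric $|u|^2/s+s|v-Au|^2$, and write $\rho(P)=\sum_{w\in P}e^{-\pi|w|^2/2}$. We expand $|\theta|^2$ as a sum over pairs $(x+u,x)$ and apply Poisson summation in $x$. This gives Weyl's inequality
$$|\theta(A)|^2\leq(2s)^{-n/2}\rho(\cL).$$

Consider the canonical filtration of $\cL$, cf.\ \cite{Gr}. Its quotients $P$ are semistable, with increasing slopes $|P|^{1/\rk P}$. The standard symplectic form identifies $\cL$ isometrically with its dual, so the filtration is preserved by taking symplectic complements. Let $M$, of rank $d$, be the step comprising the slopes less than $1/t$. Then $M\subset M^\perp$, and $\cL/M^\perp\cong M^*$ satisfies \eqref{smooth}. By Poisson summation $\rho(M)\leq(1+\delta)2^{d/2}/|M|$.

The lattice $M^\perp/M$ has rank $2(n-d)$, covolume one and slopes $\lambda\in[1/t,t]$. By Theorem \ref{RM} each of its semistable quotients $P$ has $\rho(P)\leq(Ct/\lambda)^{\rk P/2}$. A Gaussian sum over a coset is at most the sum over the lattice, so $\rho$ is submultiplicative along filtrations. Therefore
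\begin{equation}\label{M}
|\theta(A)|^2\leq(1+\delta)^2s^{-n/2}(Ct)^{n-d}/|M|.
\end{equation}

Let $U_0$ be the first projection of $M$, let $U$ be its saturation in $L$, and write $\rk U=n-j$. Thus $j\geq n-d$. Since $M$ is isotropic, $J=\{v:(0,v)\in M\}$ is orthogonal to $U$, and there is a symmetric endomorphism $R$ of $U\otimes\Q$ such that $Ru$ is the orthogonal projection of $v$ for all $(u,v)\in M$. Let $h(R)$ be the index of $\{u\in U:Ru\in U^*\}$ in $U$. It is at most $[U:U_0]$.

Write $A_U$ for the compression of $A$ to $U\otimes\R$. The quotient metric on $M/J$ is at least $|u|^2/s+s|(R-A_U)u|^2$, and $J$ has covolume at least one. Hence $|M|\geq s^{-(n-j)/2}|U|\,h(R)\,D(A_U-R)$. If $\sqrt s\geq2Ct$, then \eqref{M} gives
\begin{equation}\label{arcs}
|\theta(A)|^{2N}\leq2\big(2^j\,|U|\,h(R)\,D(A_U-R)\big)^{-N}.
\end{equation}

Suppose first that $j=0$ and $h(R)=1$. Then $R\in\cZ$ and $M$ is the graph of $R$. So $M^*$ is $L$ with the metric $s(1+s^2(A-R)^2)^{-1}$. Choose $c\in L$ with $R[x]\equiv(c,x)\bmod2$. By Poisson summation
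\begin{equation}\label{major}
\theta(A)=\varphi(A-R)\sum_{v\in L+c/2}\exp\big(-\pi s(1-is(A-R))^{-1}[v]\big).
\end{equation}
By \eqref{smooth}, applied to the vectors $2v\in M^*$, the terms with $v\neq0$ have total size at most $\delta$. The term $v=0$ occurs only if $R\in\cZ_0$. Hence all these $A$ together contribute at most $\big((1+\delta)^{2N}+2^n\delta^{2N}\big)I=(1+o(1))I$.

For the other $A$ we sum \eqref{arcs} over all remaining pairs $(U,R)$. Let $I_l$ be the integral of $D^{-N}$ over the symmetric matrices of size $l$ for the measure $\prod_{a\leq b}dA_{ab}$, so that $I_n=2^nI$ and $I_0=1$. Bordering a matrix with entries in $[0,n^{-5}]$ changes $\log D$ by less than $1/N$. Therefore $I_{n-j}\leq n^{Cjn}I_n$.

The map $A\mapsto A_U$ is a surjective homomorphism from $\Sym/\cZ_0$ to the torus of real symmetric forms on $U$ modulo integral ones. The integral forms have covolume $|U|^{-(n-j+1)}$. So the $R$ in one class modulo integral forms contribute at most
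$$2\cdot2^{-jN}|U|^{n+1-N}h(R)^{-N}I_{n-j}.$$
At most $h^{2n}$ classes have $h(R)=h$. In fact $U$ has at most $h^n$ sublattices of index $h$, and each quotient has at most $h^n$ homomorphisms to $(\Q/\Z)^{n-j}$. We sum over $U$ by applying \eqref{count} to $L\cap U^\perp$, which has rank $j$ and covolume $|U|$. The total is at most
$$2^{n+2}I\Big(\sum_{h\geq2}h^{2n-N}+\sum_{j\geq1}2^{-jN}n^{Cjn}\Big),$$
and this is $o(I)$ when $C_1$ is large.\qed\medskip

Let $w_{l,a}(T)$ be the Wishart probability density, proportional to
$$\det T^{(l-n-1)/2}e^{-\pi\tr T/a}$$
on the positive cone. Its Fourier transform is $\det(1-iaA)^{-l/2}$ and its mean is the scalar $la/2\pi$. Put $w=w_{N,s}$ and $\mu=w_{\nu,s/2}$. The mean of $\mu$ is $q/4$, and Plancherel's formula gives $w^2=I\mu$.

\begin{prop}\label{most}
For $l\geq N/2$ we have, uniformly in $X\in\Sym$,
\begin{equation}\label{wish}
\sum_{T\in\cZ}w_{l,s/2}(T+X)=1+o(1).
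\end{equation}
Moreover $\sum_{T\in\cZ\setminus\cS}\mu(T)=o(1)$.
\end{prop}

{\it Proof}. Let $B\in\cZ$ have rank $j\geq1$. The product of its nonzero eigenvalues is an integer, so $D(B)\geq s^j$. The projection of $L$ to the image of $B$ is the dual of an integral lattice, so it has covolume at most one. Hence $\{(Bx,B^2x):x\in L\}\subset L\oplus L$ has covolume at most $D(B)^2$. Its saturation determines $B$. Thus \eqref{count} gives
\begin{equation}\label{B}
\sum_{0\neq B\in\cZ}D(B)^{-N/8}\leq\sum_{j\geq1}s^{-j(N/8-8n)}(Cn)^{2jn}=o(1).
\end{equation}
The Fourier transform of $w_{l,s/2}$ at $B$ has modulus at most $(2^{-j}D(B))^{-l/2}\leq D(B)^{-N/8}$. Now \eqref{wish} follows by Poisson summation.

Next consider
$$P(A)=\sum_{T\in\cZ}w(T)\e(\tr(AT)/2)=\sum_{B\in\cZ_0}\varphi(A+B)^N.$$
By \eqref{wish} its squared norm on $\Sym/\cZ_0$ is $I\sum\mu(T)=(1+o(1))I$. We compare $P$ with $\theta^N$ on the set $\Omega$ where $sA$ has operator norm at most one. This set injects into the torus.

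For the probability density $D^{-N}/I$ and a unit vector $x$, the variable $a=sA[x]$ has density proportional to $(1+a^2)^{-(N-n+1)/2}$, cf.\ \cite{Hu}, \S2.1. So $|a|>1/2$ has probability at most $e^{-N/C}$. Using a $1/4$-net of at most $9^n$ unit vectors we find
$$\int_\Omega|\varphi|^{2N}dA=(1-o(1))I.$$
On $\Omega$ we have $\theta^N=(1+o(1))\varphi^N$, by \eqref{major} with $R=0$ and by \eqref{smooth}.

The same estimate holds for $P$. To see this, let $A\in\Omega$, let $B\in\cZ_0$ have rank $j\geq 1$, and let $G$ be the compression of $(1-isA)^{-1}$ to the image of $B$. It has norm at most $1$ and Hermitian part at least $1/2$. So $G^{-1}$ has norm at most $2$ and Hermitian part at least $1/2$. On the image of $B$ the operator $X=G^{-1}-isB$ then satisfies $|x|\leq2|Xx|$ and $|sBx|\leq5|Xx|$. Therefore
$$D(A+B)/D(A)=|\det G\det X|\geq14^{-j}D(B)\geq D(B)^{1/2},$$
and \eqref{B} gives $P=(1+o(1))\varphi^N$ on $\Omega$.

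By Proposition \ref{L2}, both $\theta^N$ and $P$ have squared norm $o(I)$ outside $\Omega$. Hence $\int|\theta^N-P|^2dA=o(I)$. Parseval's formula gives $\sum_{T\notin\cS}w(T)^2=o(I)$, as required.\qed

\begin{prop}\label{couple}
There are random matrices $W_1,\dots,W_4$, each with density $\mu$, whose sum is the scalar $q$ with probability $1-o(1)$.
\end{prop}

{\it Proof}. If $W$ has density $\mu$, put $X=\sqrt{\nu/n}\,(4W/q-1)$. As $n/\nu\to0$, the spectral distribution of $X$ tends in probability to the semicircle law on $[-2,2]$, cf.\ \cite{BY}. Its norm is at most $2+o(1)$ with probability $1-o(1)$, cf.\ \cite{DS}, Theorem II.13. So, with probability $1-o(1)$, the ordered eigenvalues are uniformly within $o(1)$ of the quantiles $\gamma_i$ of that law at the levels $(i-\frac12)/n$. These satisfy
$$\gamma_{n+1-i}=-\gamma_i,\qquad\gamma_{i+n/2}-\gamma_i\geq\pi/2.$$

The trace of $X$ is a centered Gamma variable whose shape tends to infinity. Thus $\tr X$ and $-\tr X$ are $o(1)$ apart in total variation. We may therefore choose copies $X_1,\dots,X_4$ of $X$ such that, with probability $1-o(1)$, their spectra are as above and
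$$\tr X_1+\tr X_2=\tr X_3+\tr X_4=0.$$
On this event we replace them by matrices with the same spectra and sum zero, as follows.

For $i\leq n/2$ form a $2\times2$ block of $X_1$ from the eigenvalues of indices $i$ and $i+n/2$, and a block of $X_2$ from those of indices $n+1-i$ and $n/2+1-i$. The sum of the two blocks has trace $t_i=o(1)$, and $\sum t_i=0$. Their traceless parts are plane vectors of nearly equal length, which can be rotated freely. So the sum can be any symmetric matrix of trace $t_i$ whose eigenvalues differ by a number in $[1,3]$. The same holds for $-X_3-X_4$, with traces $t_i'$.

Order the blocks so that all partial sums of the $t_i$ and of the $t'_i$ are $o(1)$. Define
$$x_1=1,\qquad x_{2i-1}+x_{2i}=t_i,\qquad x_{2i}+x_{2i+1}=t_i'.$$
Then $x_{n+1}=x_1$ and $x_i=(-1)^{i-1}+o(1)$. Hence $X_1+X_2$ and $-X_3-X_4$ can both be made equal to $\operatorname{diag}(x_1,\dots,x_n)$.

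Finally we conjugate all four matrices by one independent orthogonal matrix with Haar distribution. Each recovers the law of $X$, because that law is invariant under conjugation.\qed

\begin{thm}\label{integrable}
Let $L$ be a unimodular lattice of sufficiently large even rank $n$. For every integer $q\geq Cn\log^3n$, the lattice $\sqrt q\,L$ embeds isometrically in $\Z^l$ for some $l$.
\end{thm}

{\it Proof}. It suffices to write the scalar $q$ as $\sum x_i\otimes x_i$ with $x_i\in L$, for then the $(x_i,\cdot)$ are the required coordinates. The integers $q$ with this property are closed under addition. So we may assume that $q$ lies in the range fixed above.

We round the matrices of Proposition \ref{couple} to $\cZ$ with Gaussian weights, as is done in lattice sampling, cf.\ \cite{Pe}. Let $\gamma$ be the centered Gaussian density on $\Sym$ with covariance $t^2$. Given $W_1,\dots,W_4$ with sum $q$, choose $T_1,T_2,T_3\in\cZ$ independently with probabilities proportional to $\gamma(T_i-W_i)$. Put $T_4=q-T_1-T_2-T_3\in\cZ$.

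By Poisson summation and \eqref{smooth} for $t\cZ_0$, a Gaussian density on $\Sym$ or $\Sym\times\Sym$ with covariance at least $t^2/3$ has sum $1+o(1)$ over $\cZ$ or $\cZ\times\cZ$, whatever its center. Hence the conditional probability of $T_i=T$ is $(1+o(1))\gamma_i(T-W_i)$, where now $\gamma_i=\gamma$ for $i\leq3$ and $\gamma_4=\gamma*\gamma*\gamma$. We claim that
\begin{equation}\label{round}
\sum_{T\in\cZ}|\mu*\gamma_i-\mu|(T)=o(1).
\end{equation}
Granting this, Proposition \ref{most} shows that with probability $1-o(1)$ all four $T_i$ lie in $\cS$, and the theorem follows.

To prove \eqref{round}, write $\mu=f*f*f$ with $f=w_{\nu/3,s/2}$. By \eqref{wish} for one factor $f$, and by the heat equation, the sum is at most $Ct^2\|\Delta(f*f)\|_1$. Let $\xi_1,\xi_2$ be independent copies of $\nabla\log f(W)$, where $W$ has density $f$, and let $J$ be their covariance. Putting one derivative on each factor, we get
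$$\|\Delta(f*f)\|_1\leq\E|\langle\xi_1,\xi_2\rangle|\leq(\tr J^2)^{1/2}\leq n\|J\|.$$
Now $J$ is the mean of the Hessian of $-\log f$, so that
$$J[B]\leq N\,\E\tr(W^{-1}BW^{-1}B)\leq N\tr\big(B^2\,\E W^{-2}\big).$$
With $l=\nu/3$, the inverse Wishart moment $\E W^{-2}$ is the scalar
$$\Big(\frac{4\pi}s\Big)^2\frac{l-1}{(l-n)(l-n-1)(l-n-3)}\leq\frac C{N^2s^2},$$
cf.\ \cite{Ro}. Hence the sum in \eqref{round} is at most $Ct^2n/(Ns^2)=o(1)$.\qed\medskip

Every integral lattice of rank $n$ lies in a unimodular lattice of rank at most $n+3$, cf.\ \cite{CS}. So the theorem extends to all integral lattices of rank $n\geq 2$.

\section{The map $\Theta_r$}

We now put the pieces together. Fix an even $r$. We call an integral lattice $L$ of rank $n$ \emph{good} if
$$W(L)\A_r^j\subset\A_r^{n+j}$$
for some $j$, and hence for all large $j$.

\begin{prop}\label{good}
Let $L\subset L_1$ be integral lattices of the same rank, and suppose that $\sqrt{r/2}\,L^*$ embeds in some $\Z^l$. Then $L$ is good if and only if $L_1$ is good.
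\end{prop}

{\it Proof}. If $L$ is good, so is $L_1$ by \eqref{W}.

For the converse, regard $L^*$ as a sublattice of the dual of $Z=\sqrt{r/2}\,\Z^l$. The orthogonal projection of $Z$ to $L\otimes\R$ pairs integrally with $L^*$, so it lies in $L$. Let $L'$ be the projection of $Z$ to the orthogonal complement. Its scalar products are differences of integers, so it is an integral lattice. As $Z$ has finite index in $L\oplus L'$, we get from \eqref{W}
$$W(L_1)W(L')\subset W(L)W(L')\subset\A_r^l.$$

The space on the left has no base point on the Satake compactification, and therefore none on $\Proj\A_r$. By the Nullstellensatz, $\A_r^{l+j}=W(L_1)W(L')\A_r^j$ for large $j$. Thus
$$W(L)\A_r^{l+j}=W(L_1)\,W(L)W(L')\,\A_r^j\subset W(L_1)\A_r^{l+j},$$
and $L$ is good if $L_1$ is.\qed\medskip

Mumford asked, in genus one, which cusp forms are polynomials in theta-constants, cf.\ \cite{Mu}, Chapter I. In large even weight we can answer this in any genus, with an order that does not depend on the weight.

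\begin{thm}\label{cusp}
Let $4\mid m$, $m\mid r$ and $r\geq Cmg\log^3(2g)$. Then every cusp form of sufficiently large even weight for $\Gamma_g(m)$ is a polynomial in the theta-constants of order $r$.
\end{thm}

{\it Proof}. Choose a multiple $k_0\leq Cg$ of $4$ so large that Propositions \ref{mult} and \ref{basis} apply in weights at least $k_0$, and Theorem \ref{integrable} applies in rank $n=2k_0$. We claim that $L=\sqrt{m/2}\,\Lambda$ is good for every even unimodular lattice $\Lambda$ of rank $n$.

We have $\sqrt{r/2}\,L^*=\sqrt{r/m}\,\Lambda$. So, by Theorem \ref{integrable}, Proposition \ref{good} applies to each such $L$.

The lattice $\Z^n$ is good by \eqref{four}. It contains a copy of $\sqrt{m/2}\,E_8^{n/8}$, because $\Z^8$ contains copies of $\sqrt2E_8$ and of $\sqrt{m/4}\,\Z^8$. This proves the claim for $\Lambda=E_8^{n/8}$.

Suppose that $\Lambda_1$ and $\Lambda_2$ are neighbours, that is, $\Lambda_1\cap\Lambda_2$ has index $2$ in both. Then $\sqrt{m/2}\,(\Lambda_1+\Lambda_2)$ is integral. Applying Proposition \ref{good} twice, we pass from the claim for $\Lambda_1$ to the claim for $\Lambda_2$. By Kneser's theorem any two even unimodular lattices of the same rank are joined, up to isometry, by a chain of even neighbours, cf.\ \cite{CL}, \S3.1. The claim follows.

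There are finitely many classes of $\Lambda$. Hence Proposition \ref{basis} gives $S_{k_0}\A_r^j\subset\A_r$ for all large $j$. For large even $k$, Proposition \ref{mult} and \eqref{four} now give
$$S_k=S_{k_0}\A_2^{2k-2k_0}\subset S_{k_0}\A_r^{2k-2k_0}\subset\A_r.\eqno\qed$$

Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following properties.

(i) If $g\geq1$, $4\mid r$ and $r\geq Cg\log^3(2g)$, then
$$\Th_r:R_{g,r}^{2k}\to[\Gamma_g,k]$$
is surjective for all sufficiently large $k$ divisible by $4$, and
$$\Theta_r:\overline{\H_g/\Gamma_g}\to\Proj R_{g,r}$$
is a closed embedding.

(ii) If $g\geq C$ and $r\leq g/18$ is even, then $\Th_r$ is surjective in no weight $k\geq g/2$ divisible by $4$, and $\Theta_r$ is not an embedding.
\end{thm}

{\it Proof}. (i) The hypothesis for $g$ implies the hypothesis for every smaller genus. We argue by induction, genus $0$ being trivial. Let $F\in[\Gamma_g,k]$ with $k$ large. By \eqref{Phi} there is a code polynomial $P$ such that $F-\Th_r(P)$ is a cusp form. This form lies in $\A_r$ by Theorem \ref{cusp} with $m=4$, hence in the image of $\Th_r$ by \eqref{inv}. A graded homomorphism which is surjective in all large degrees induces a closed embedding, and $\Proj M(\Gamma_g)^{(4)}$ is the Satake compactification.

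(ii) We use the obstruction to integrability of \cite{CS}. Put $n=8\lfloor g/8\rfloor$. By the theorem of Conway and Thompson there is an even unimodular lattice $\Lambda$ of rank $n$ and minimal norm at least $(1-o(1))n/(2\pi e)$, cf.\ \cite{MH}, II.9. Since $2\pi e<18$, the minimal norm exceeds $r$ when $g$ is large.

Suppose that $\sqrt r\,\Lambda$ embeds in some $\Z^l$. The coordinates have the form $(x_i,\cdot)$ with $x_i\in\Lambda$, and we may assume $x_1\neq0$. Then
$$r(x_1,x_1)=\sum_i(x_i,x_1)^2\geq(x_1,x_1)^2,$$
which is impossible. So $\Lambda$ is contained in no lattice $\Lambda(\mathcal C)$.

Consider the Fourier coefficient attached to a Gram matrix of $\Lambda$, bordered by zeros. It vanishes on the image of $\Th_r$, but not on the theta series of $\Lambda\oplus E_8^j$ for any $j\geq0$. This proves the first assertion. If $\Theta_r$ were an embedding, Serre's vanishing theorem would make $\Th_r$ surjective in all large multiples of some degree.\qed\medskip

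Thus the least $r$ for which $\Theta_r$ is an embedding is $g^{1+o(1)}$. We have not determined its exact order, nor estimated the weight from which surjectivity begins. The bound in Section 4 has the shape $t^2n\log n$, so a sharper reverse Minkowski theorem lowers the power of the logarithm; see \cite{LRR} for recent work on such theorems.\smallskip

We end by restating (i) for the ring $\C[\vartheta_\Lambda]$ of theta series of even unimodular lattices, which lies between the image of $\Th_r$ and $M(\Gamma_g)^{(4)}$. For $r=2$ and $g\geq4$ the conclusion is false by \cite{OS}.

\begin{cor}
If $4\mid r$ and $r\geq Cg\log^3(2g)$, the homomorphism
$$\Th_r:R_{g,r}\to\C[\vartheta_\Lambda]$$
has finite dimensional cokernel. Apart from finitely many weights, $M(\Gamma_g)^{(4)}$ is a quotient of the ring of invariants of the Clifford--Weil group of $\Z/r\Z$.
\end{cor}

\begin{thebibliography}{99}

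\bibitem{AB} Arakawa, T., B\"ocherer, S., A note on the restriction map for Jacobi forms, Abh. Math. Sem. Univ. Hamburg 69 (1999), 309--317.

\bibitem{BY} Bai, Z. D., Yin, Y. Q., Convergence to the semicircle law, Ann. Probab. 16 (1988), 863--875.

\bibitem{BDHO} Bannai, E., Dougherty, S. T., Harada, M., Oura, M., Type II codes, even unimodular lattices, and invariant rings, IEEE Trans. Inform. Theory 45 (1999), 1194--1205.

\bibitem{BCIL} Beli, C. N., Chan, W. K., Icaza, M. I., Liu, J., On a Waring's problem for integral quadratic and hermitian forms, Trans. Amer. Math. Soc. 371 (2019), 5505--5527.

\bibitem{Bo} B\"ocherer, S., \"Uber die Fourier-Jacobi-Entwicklung Siegelscher Eisensteinreihen, Math. Z. 183 (1983), 21--46.

\bibitem{CL} Chenevier, G., Lannes, J., Automorphic forms and even unimodular lattices, Springer, 2019.

\bibitem{CS} Conway, J. H., Sloane, N. J. A., Low-dimensional lattices V. Integral coordinates for integral lattices, Proc. Roy. Soc. London Ser. A 426 (1989), 211--232.

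\bibitem{DS} Davidson, K. R., Szarek, S. J., Local operator theory, random matrices and Banach spaces, Handbook of the geometry of Banach spaces I, North-Holland, 2001, 317--366.

\bibitem{Du} Duke, W., On codes and Siegel modular forms, Internat. Math. Res. Notices 1993, no. 5, 125--136.

\bibitem{GPR} Gelbart, S., Piatetski-Shapiro, I., Rallis, S., Explicit constructions of automorphic $L$-functions, Lecture Notes in Math. 1254, Springer, 1987.

\bibitem{Gr} Grayson, D. R., Reduction theory using semistability, Comment. Math. Helv. 59 (1984), 600--634.

\bibitem{Hu} Hua, L. K., Harmonic analysis of functions of several complex variables in the classical domains, Amer. Math. Soc., 1963.

\bibitem{Ig1} Igusa, J., On the graded ring of theta-constants, Amer. J. Math. 86 (1964), 219--246.

\bibitem{Ig2} Igusa, J., On the variety associated with the ring of Thetanullwerte, Amer. J. Math. 103 (1981), 377--398.

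\bibitem{Kl} Klingen, H., Introductory lectures on Siegel modular forms, Cambridge Univ. Press, 1990.

\bibitem{KS} Kohnen, W., Skoruppa, N.-P., A certain Dirichlet series attached to Siegel modular forms of degree two, Invent. Math. 95 (1989), 541--558.

\bibitem{LRR} Letwin, B., Reis, V., Rothvoss, T., Strongly log-concave measures and lattices, arXiv:2610.29238.

\bibitem{Li} Li, J.-S., Non-vanishing theorems for the cohomology of certain arithmetic quotients, J. Reine Angew. Math. 428 (1992), 177--217.

\bibitem{MH} Milnor, J., Husemoller, D., Symmetric bilinear forms, Springer, 1973.

\bibitem{Mu} Mumford, D., Tata lectures on theta I, Birkh\"auser, 1983.

\bibitem{NRS} Nebe, G., Rains, E. M., Sloane, N. J. A., Self-dual codes and invariant theory, Springer, 2006; see also arXiv:math/0311046.

\bibitem{OS} Oura, M., Salvati Manni, R., On the image of code polynomials under theta map, arXiv:0803.4389.

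\bibitem{Pe} Peikert, C., An efficient and parallel Gaussian sampler for lattices, CRYPTO 2010, Lecture Notes in Comput. Sci. 6223, 80--97.

\bibitem{RS} Regev, O., Stephens-Davidowitz, N., A reverse Minkowski theorem, Ann. of Math. (2) 199 (2024), 1--49.

\bibitem{Ro} von Rosen, D., Moments for the inverted Wishart distribution, Scand. J. Statist. 15 (1988), 97--109.

\bibitem{Ru} Runge, B., Codes and Siegel modular forms, Discrete Math. 148 (1996), 175--204.

\bibitem{We} Weil, A., Sur la formule de Siegel dans la th\'eorie des groupes classiques, Acta Math. 113 (1965), 1--87.

\bibitem{Ya} Yamazaki, T., Rankin--Selberg method for Siegel cusp forms, Nagoya Math. J. 120 (1990), 35--49.

\end{thebibliography}
\end{document}
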